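\documentclass[leqno]{article}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\Hy{{\mathbb H}}
\def\La{\Lambda}
\def\la{\lambda}
\def\Ga{\Gamma}
\def\om{\omega}
\def\ep{\epsilon}
\def\cB{{\mathcal B}}
\def\cE{{\mathcal E}}
\def\cP{{\mathcal P}}
\def\fS{{\mathfrak S}}
\def\supp{{\rm supp}\,}
\def\Fl{{\rm Fl}}
\def\lr#1{\langle{#1}\rangle}
\def\pf{\noindent Proof: }
\def\qed{\hfill{$\Box$}\vspace{2mm}}

\begin{document}

\title{On the essential spectral gap for convex cocompact hyperbolic manifolds of arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every noncompact convex cocompact hyperbolic manifold has an essential spectral gap. This was known for surfaces and, in higher dimensions, under assumptions on the limit set, such as porosity on lines. The proof is a weighted energy estimate in which the logarithm of the scale plays the role of time. The weight is effective except near the round spheres contained in the limit set, where we use curvature instead. The same weight gives a fractal uncertainty principle in $\R^n$, assuming only that the two sets contain no pair of orthogonal flat pieces at dual scales.
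\end{abstract}

\section{Introduction}

Let $\Ga$ be a discrete torsion-free subgroup of $G=SO_0(n+1,1)$, $n\geq1$, with limit set $\La\subset{\mathbb S}^n=\partial\Hy^{n+1}$. We assume that $M=\Ga\backslash\Hy^{n+1}$ is noncompact and convex cocompact, that is, $\Ga$ acts cocompactly on the convex hull ${\mathcal C}$ of $\La$. Then $\La$ is nowhere dense and every nontrivial element of $\Ga$ is loxodromic. The resolvent
\[
R_M(\la)=(-\Delta-n^2/4-\la^2)^{-1}:L^2_{\rm comp}(M)\to L^2_{\rm loc}(M)
\]
continues meromorphically from ${\rm Im}\,\la>0$ to ${\mathbb C}$ (\cite{MM}). One says that $M$ has an essential spectral gap if there are only finitely many poles in ${\rm Im}\,\la\geq-\beta$ for some $\beta>0$.

For a set $X$ we write $d_X$ for the distance to $X$ and $X(r)=\{d_X\leq r\}$. For smooth $\chi$ supported away from the diagonal of ${\mathbb S}^n\times{\mathbb S}^n$ put
\[
\cB_\chi f(x)=(2\pi h)^{-n/2}\int_{{\mathbb S}^n}|x-y|^{2i/h}\chi(x,y)f(y)\,dy .
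\]
All norms are $L^2$ norms or operator norms on $L^2$. We start from the criterion of Dyatlov and Zahl.

\begin{lem}\label{lem:DZ}
{\rm (\cite[Theorem 3]{DZ})} Let $\beta_0>0$ and $0<\theta<1$. Assume that for every $\chi$ and every $C_1>0$
\begin{equation}\label{eq:FUP}
\|1_{\La(C_1h^\theta)}\,\cB_\chi\,1_{\La(C_1h^\theta)}\|=O(h^{\beta_0}),\quad h\to0 .
\end{equation}
Let $0<\beta<\beta_0$. Then $R_M$ has finitely many poles in ${\rm Im}\,\la\geq-\beta$, and for any $\psi\in C_0^\infty(M)$ and $\ep>0$ there is $C$ such that
\begin{equation}\label{eq:res}
\|\psi R_M(\la)\psi\|\leq C|\la|^{-1+2|{\rm Im}\la|+\ep},\quad -\beta\leq{\rm Im}\,\la\leq0,\;\;|{\rm Re}\,\la|\geq C .
\end{equation}
\end{lem}

The main result of this paper is the following.

\begin{thm}\label{thm:main}
For every noncompact convex cocompact $M=\Ga\backslash\Hy^{n+1}$ the estimate \eqref{eq:FUP} holds with some $\beta_0>0$ and $\theta<1$. Consequently $M$ has an essential spectral gap, with the resolvent bound \eqref{eq:res}.
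\end{thm}

This is the constant curvature case of Zworski's conjecture \cite{Zw} that hyperbolic trapping implies a gap. Let $\delta$ be the dimension of $\La$. For $\delta<n/2$ the gap is due to Patterson \cite{Pa} and Sullivan \cite{Su}. Improvements of their bound, which reach $\delta$ equal or close to $n/2$, were obtained in \cite{Na, St, DZ, BLT}. Bourgain and Dyatlov \cite{BD} settled the case $n=1$. For $n\geq2$, after work of Han and Schlag \cite{HS}, Cohen \cite{Co} obtained a gap whenever $\La$ is porous on lines. This hypothesis fails as soon as $M$ contains a closed totally geodesic surface, since $\La$ then contains a circle. Every $M$ of dimension at least $3$ whose convex core has nonempty interior and totally geodesic boundary is of this kind, in the sense that $\La$ contains circles. To our knowledge such limit sets have not been treated in general.

Our argument also strengthens the fractal uncertainty principles of \cite{BD, Co}, which we do not use.

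\begin{defin}\rm
Let $L\subset\R^n$ be a linear subspace. A set $X\subset\R^n$ is $\nu$-porous along $L$ at scale $r$ if for every $x\in\R^n$ there is $v\in L$ with $|v|\leq r$ and $d_X(x+v)\geq\nu r$. If $L=\R^n$ we say that $X$ is $\nu$-porous at scale $r$.
\end{defin}

\begin{thm}\label{thm:flat}
For every $\nu\in(0,1)$ there are $C,\beta>0$, depending only on $n$ and $\nu$, with the following property. Let $0<h\leq1$ and let $X,Y\subset\R^n$ be closed. Assume that for every $r\in[h,1]$ and every linear subspace $L$, $0\leq\dim L\leq n$,
\begin{equation}\label{eq:alt}
\left\{\begin{array}{l}
\mbox{either $X$ is $\nu$-porous along $L$ at scale $r$,}\\
\mbox{or $Y$ is $\nu$-porous along $L^\perp$ at scale $h/r$.}
\end{array}\right.
\end{equation}
Then $\|1_X(x)1_Y(hD)\|\leq Ch^\beta$.
\end{thm}

\begin{rem}\rm
The theorem of \cite{Co} is the case where $X$ is porous and $Y$ is porous along every line. In Theorem \ref{thm:flat} both sets may contain lines or planes. Orthogonal pairs have to be excluded: if $X$ and $Y$ are the $h$-neighborhoods of the unit balls of $L$ and $L^\perp$, the norm does not tend to $0$. For discrete Cantor sets in the plane, orthogonal lines were shown to be the only obstruction in \cite{Co2}, answering a question of \cite{Dy}.
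\end{rem}

\begin{rem}\rm
The exponents come from compactness arguments and are not effective. In Theorem \ref{thm:main} the size of the gap depends on $\Ga$.
\end{rem}

\section{Idea of the proof of Theorem \ref{thm:main}}

For hyperbolic operators whose double characteristics pass from effective to non-effective, Nishitani \cite{Ni} conjugates by a power of a function built from $w=(\hat\phi_2^2+\lr{\xi'}^{-1})^{1/2}$, a regularized distance. The derivative of this weight has a sign. The weight is cut off to the effective side, and a different source of positivity is used on the other side. We follow this scheme, with $\log r$ as time and
\[
w=(d_X^2+r^2)^{1/2},\quad T_r=(r/w)^s .
\]
Here $s$ is small, whereas the power in \cite{Ni} is large. Logarithms of regularized distances also appear as escape functions in \cite{Sj2}, and the induction on scales in \cite{BD} is a discrete ancestor of our energy inequality.

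Suppose $\supp\hat u\subset Y$. For small $s$ the Fourier transform of $T_ru$ is still concentrated near $Y$. Hence $\|T_ru\|$ grows like a power of $r$, unless $T_ru$ is at the same time concentrated near $X$ (Section \ref{sec:weight}). A compactness argument shows that this can only happen where $X$ is flat (Sections \ref{sec:supp} and \ref{sec:single}). The set $\La$ is flat only near round spheres, which have bounded overlap at each scale. Their curvature prevents $T_ru$ from concentrating there (Section \ref{sec:sphere}). The few spheres which are too large for this argument are cut off from the weight and handled in Section \ref{sec:large}.

The remainder of this section describes the flat parts of $\La$. We may assume $\La\neq\emptyset$. Call a totally geodesic subspace $P\subset\Hy^{n+1}$ with $\dim P\geq2$ {\it periodic} if its stabilizer in $\Ga$ acts cocompactly on it. Then $P\subset{\mathcal C}$, $P\neq\Hy^{n+1}$, and the $\Ga$-orbit of $P$ is locally finite. Let $\cP$ be the set of maximal periodic subspaces.

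\begin{lem}\label{lem:F}
Let $F\subset G$ be a closed connected subgroup containing a unipotent one-parameter subgroup, with $\Ga\cap F$ cocompact in $F$. Then $F$ preserves a periodic subspace.
\end{lem}
\pf
Clearly $F$ fixes no point of $\Hy^{n+1}$. Suppose that it fixes a point of ${\mathbb S}^n$. Let ${\mathfrak n}$ be the nilradical of the Lie algebra ${\mathfrak p}$ of the stabilizer of this point. The Lie algebra ${\mathfrak f}$ of $F$ meets ${\mathfrak n}$ nontrivially. Since $F$ is noncompact, $\Ga\cap F$ contains a loxodromic element $\gamma$. The eigenvalues of ${\rm Ad}\,\gamma$ have modulus $1$ on ${\mathfrak p}/{\mathfrak n}$ and a common modulus different from $1$ on ${\mathfrak n}$. So $F$ is not unimodular, which is impossible for a group with a lattice.

A connected subgroup without fixed points in $\Hy^{n+1}\cup{\mathbb S}^n$ preserves a totally geodesic subspace of dimension at least $2$ and acts transitively on it (\cite[Section 4.4]{CG}). The group $\Ga\cap F$ acts cocompactly on this subspace.
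\qed

Fix $o\in\Hy^{n+1}$ and the standard subgroups $SO_0(m,1)\subset G$ whose orbits through $o$ are totally geodesic. Choose $U=\{u_t\}$ and $\{a_\ell\}$ in $SO_0(2,1)$ so that $gu_to$ is a horocycle and $ga_\ell o$ tends to its center as $\ell\to+\infty$. We use the following two theorems.
\begin{description}
\item{\rm(R)} (Ratner \cite{Ra}) The support of an ergodic $U$-invariant probability measure on $\Ga\backslash G$ is a closed orbit $\Ga\backslash\Ga Fg$, where $F$ is closed and connected and contains a unipotent one-parameter subgroup.
\item{\rm(MS)} (Mozes and Shah \cite[Theorem 1.1]{MS}) If such measures $\mu_i$ converge to a probability measure $\mu$, then $\supp\mu$ has the same form, and for large $i$ we have $\supp\mu_i\subset(\supp\mu)g_i$ with some $g_i\in G$.
\end{description}
All our measures will live over the compact set $\Ga\backslash{\mathcal C}$, so Lemma \ref{lem:F} applies to $F$. Hence every set $Fgo$ is at bounded distance from a periodic subspace.

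The next proposition is not claimed to be new; see \cite{MMO} for $n=2$, and \cite{LO} and later work of its authors for higher dimensions. We include a proof.

\begin{pro}\label{pro:P}
The set $\cP$ consists of finitely many $\Ga$-orbits, and every circle contained in $\La$ lies in $\partial P$ for some $P\in\cP$.
\end{pro}
\pf
Suppose that $P_i\in\cP$ are pairwise inequivalent. We may assume that they have the same dimension $m$, and we put $H=SO_0(m,1)$. The frames adapted to $P_i$ project to a compact subset of $\Ga\backslash G$ with an $H$-invariant probability measure. Let $\mu_i$ be an $H$-ergodic component. By Moore's theorem \cite{Mo} it is $U$-ergodic. Its support contains an orbit $\Ga\backslash\Ga g_i'H$ with $g_i'Ho=P_i$.

Pass to a convergent subsequence and apply (MS). The connected set $g_i'H$ lies in a single component $\gamma_iFgg_i$ of $\Ga Fgg_i$. Thus $P_i$ stays at bounded distance from $\gamma_iP$, where $P$ is the periodic subspace preserved by $F$. It follows that $P_i\subset\gamma_iP$, and $P_i=\gamma_iP$ by maximality. This contradiction proves the first assertion. Since $\Ga\backslash{\mathcal C}$ is compact, we deduce that
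\begin{equation}\label{eq:overlap}
\mbox{balls of a given radius meet a bounded number of members of $\cP$.}
\end{equation}

Now let $\Pi\subset{\mathcal C}$ be a plane whose boundary circle lies in no $\partial P$, $P\in\cP$. Each $\partial P$ meets this circle in at most two points, so some $\xi\in\partial\Pi$ lies in no $\partial P$. Choose $g$ with $gSO_0(2,1)o=\Pi$ such that $gu_to$ is centered at $\xi$. Let $\mu$ be a limit of the averages of $\Ga gu_t$ over intervals $[0,t_j]$, $t_j\to\infty$.

Apply (R) to the ergodic components of $\mu$. For $\mu$-almost every $\Ga g'$, the horocycle $g'Uo$ is at bounded distance from some $P\in\cP$. Its center then lies in $\partial P$, so $d_P(g'a_\ell o)\to0$ as $\ell\to\infty$. Hence for every $\ep\in(0,1)$ there is $\ell$ such that, with
\[
q_P(t)=\sinh^2d_P(gu_ta_\ell o),
\]
the set $\{t\in[0,t_j]:\min_Pq_P(t)<\ep\}$ has measure larger than $t_j/2$ for large $j$.

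On the other hand, the hyperboloid model shows that $q_P$ is a polynomial of degree at most $4$. It is unbounded because $\xi\notin\partial P$. Only finitely many $P$ have $q_P(0)<1$. So for large $j$ we have $\sup_Iq_P=1$ on every component $I$ of every set $\{q_P<1\}\cap[0,t_j]$. The Remez inequality gives $|\{q_P<\ep\}\cap I|\leq C\ep^{1/4}|I|$. Summing over $I$ and $P$ with \eqref{eq:overlap}, we get $t_j/2\leq C\ep^{1/4}t_j$, where $C$ is independent of $\ell$ and $\ep$. This is false for small $\ep$.
\qed

From now on we use the upper half-space model with $\infty\notin\La$. Then $\La$ is a compact subset of $\R^n$, and $\fS=\{\partial P:P\in\cP\}$ is a family of round spheres of dimensions between $1$ and $n-1$. It is empty if $n=1$.

\begin{defin}\rm
For $0<\kappa<1$ let $\Fl_\kappa(X,r)$ be the set of $x\in\R^n$ for which there is a unit vector $\om$ with $d_X(x+t\om)\leq\kappa r$ for all $|t|\leq r/\kappa$.
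\end{defin}

\begin{lem}\label{lem:geom}
\begin{description}
\item{\rm(i)} There is $\nu>0$ such that $g\La\cap\R^n$ is $2\nu$-porous at all scales for every M\"obius map $g$. Hence its $t$-neighborhood is $\nu$-porous at all scales $\geq t/\nu$.
\item{\rm(ii)} A ball of radius $r$ meets at most $C$ spheres of $\fS$ of radius $\geq r$, where $C$ is independent of the ball.
\item{\rm(iii)} For every $K\geq1$ there is $\kappa\in(0,1/2)$ such that, for all $r>0$, each point of $\Fl_{2\kappa}(\La,r)$ lies in $S(r)$ for some $S\in\fS$ of radius $\geq Kr$.
\end{description}
\end{lem}
\pf
Suppose that $g_j$ are M\"obius maps and that each $g_j\La$ contains two points whose spherical distance is bounded below. Then $g_j{\mathcal C}$ meets a fixed ball of $\Hy^{n+1}$. After multiplying $g_j$ on the right by elements of $\Ga$, a subsequence converges to a M\"obius map $g$.

If (i) fails, we apply similarities and find $g_j\La$ which is $1/j$-dense in the unit ball. Then $g\La$ contains this ball, which is impossible.

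If (iii) fails, we normalize the point to $0$, the scale to $1$ and the direction to $e_1$. We obtain $g_j\to g$ with $\R e_1\cup\{\infty\}\subset g\La$. By Proposition \ref{pro:P} this circle lies in $gS$ for some $S\in\fS$. For large $j$ the sphere $g_jS$ then meets the unit ball and has radius at least $K$, a contradiction.

Finally, if $\partial P$ has radius $\geq r$ and meets $B(x,r)$, then $P$ passes within a bounded hyperbolic distance of $(x,r)$. So (ii) follows from \eqref{eq:overlap}.
\qed

\section{Weight functions}\label{sec:weight}

Let $X,Y\subset\R^n$ be closed and nonempty. For $r>0$ and $0<s\leq1/2$ define $w$ and $T_r$ as above. Then $0<T_r\leq1$, and $T_r=1$ on $X$. Since $w\geq r$ and $w$ is $1$-Lipschitz, we have
\begin{equation}\label{eq:temp}
T_r(x)\leq(1+|x-x'|/r)^s\,T_r(x').
\end{equation}
Moreover
\begin{equation}\label{eq:der}
r\partial_r\log T_r=s\,\frac{d_X^2}{w^2},\qquad \frac12\min(1,d_X/r)^2\leq\frac{d_X^2}{w^2}\leq1 .
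\end{equation}
With the unitary Fourier transform, set
\[
\cE_r(v)=\|\min(1,d_X/r)\,v\|+\|\min(1,r\,d_Y)\,\hat v\| .
\]

\begin{lem}\label{lem:comm}
For every $\ep>0$ there is $C_\ep$, depending only on $n$ and $\ep$, such that $u\in L^2$, $\supp\hat u\subset Y$ and $v=T_ru$ imply
\[
\|\min(1,r\,d_Y)\,\hat v\|\leq(\ep+C_\ep s)\|v\| .
\]
\end{lem}
\pf
By scaling we take $r=1$ and write $T=T_1$. Mollifying an indicator function, we find $0\leq q\leq1$ with $q=0$ on $Y$, $q=1$ outside $Y(\ep)$, and $|\partial^\alpha q|\leq C_{\alpha,\ep}$. Since $\min(1,d_Y)\leq\ep+q$, it suffices to estimate $q(D)v$.

Let $Q_j$ be the unit cube centered at $j\in{\mathbb Z}^n$. The kernel of $q(D)$ decreases rapidly away from the diagonal, so
\[
\|1_{Q_i}q(D)1_{Q_j}\|\leq C_\ep\lr{i-j}^{-n-2}.
\]
By \eqref{eq:temp} we have $T^{\pm1}=T(j)^{\pm1}(1+O(s))$ on $Q_j$, and $T(i)/T(j)=1+O(s\lr{i-j})$. Therefore
\[
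\|1_{Q_i}\big(Tq(D)T^{-1}-q(D)\big)1_{Q_j}\|\leq C_\ep s\lr{i-j}^{-n-1}.
\]
Schur's test gives $\|Tq(D)T^{-1}-q(D)\|\leq C_\ep s$. It remains to note that $Tq(D)T^{-1}v=Tq(D)u=0$.
\qed

\begin{pro}\label{pro:energy}
For every $k\geq1$ there is $s_0=s_0(n,k)>0$ such that the following holds for $0<s\leq s_0$. If $\supp\hat u\subset Y$ and
\[
\|T_ru\|\leq k\,\cE_r(T_ru)\quad\mbox{for all}\;\;r\in[r_0,r_1],
\]
then $\|1_Xu\|\leq(r_0/r_1)^{s/8k^2}\|u\|$.
\end{pro}
\pf
Take $\ep=1/4k$ and $C_\ep s_0\leq1/4k$ in Lemma \ref{lem:comm}. Then
\[
\|\min(1,d_X/r)T_ru\|\geq\|T_ru\|/2k ,
\]
and \eqref{eq:der} yields
\[
r\frac{d}{dr}\|T_ru\|^2=2s\|(d_X/w)T_ru\|^2\geq\frac{s}{4k^2}\|T_ru\|^2 .
\]
Integrate, and use $\|1_Xu\|\leq\|T_{r_0}u\|$ and $\|T_{r_1}u\|\leq\|u\|$.
\qed

\section{Supports of $f$ and $\hat f$}\label{sec:supp}

In this section $f\neq0$ is a tempered distribution, $X=\supp f$ and $Y=\supp\hat f$. The first lemma is a variant of the H\"ormander--Kashiwara theorem on normals to the support (\cite[Section 8.5]{Ho}). We prove it with the FBI transform, as in \cite{Sj1}.

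\begin{lem}\label{lem:normal}
Let $x_0\in X$ be a nearest point to $a\in\R^n$, and put $\om=a-x_0$. Then $d_Y(\la\om)=o(|\la|)$ as $\la\to\pm\infty$.
\end{lem}
\pf
The case $\om=0$ is trivial. After a translation and a dilation we have $x_0=0$ and $|\om|=1$, so that $d_X(p\om)=p$ for $0\leq p\leq1$. If the assertion fails, there are $t_0\in\{1,-1\}$, $\ell\in(0,1)$ and a sequence $\la\to+\infty$ with $d_Y(-\la t_0\om)\geq2\ell\la$. Consider the entire functions
\[
F_\la(z)=\lr{f,e^{-\la(z-\cdot)^2/2}}=\la^{-n/2}\lr{\hat f,e^{iz\cdot\xi-|\xi|^2/2\la}} .
\]
For $z=x+iy$, the two test functions have moduli
\[
e^{\la|y|^2/2-\la|x-\cdot|^2/2}\quad\mbox{and}\quad e^{\la|y|^2/2-|\xi+\la y|^2/2\la}.
\]
Cut them off to arbitrarily small fixed neighborhoods of $X$ and $Y$. As $f$ is tempered, we obtain, locally uniformly in $z$,
\[
\la^{-1}\log|F_\la(z)|\leq\tfrac12|y|^2-\tfrac12\max\{d_X(x),\la^{-1}d_Y(-\la y)\}^2+o(1).
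\]
Let $0<\ep<\ell$, and let $x$ be real with $|x|\leq\ep^2$. The function
\[
H(\zeta)=\la^{-1}\log|F_\la(x+\zeta\om)|+\tfrac12{\rm Re}\,\zeta^2,\quad\zeta=p+it,
\]
is subharmonic and satisfies
\[
H\leq\tfrac12p^2-\tfrac12\max\{d_X(x+p\om),\la^{-1}d_Y(-\la t\om)\}^2+o(1).
\]
On the rectangle $-\ep\leq p\leq\ell-\ep$, $|t|\leq1$, this gives $H\leq\ep^2+o(1)$, because $d_X(x+p\om)\geq p-\ep^2$. On the side $t=t_0$ it gives $H\leq-\ell^2+o(1)$. By the maximum principle,
\[
H\leq\ep^2-\ell^2\sin\frac{\pi(p+\ep)}{\ell}\cdot\frac{\sinh(\pi(1+t_0t)/\ell)}{\sinh(2\pi/\ell)}+o(1).
\]
At $\zeta=0$ the right-hand side is at most $\ep^2-c_\ell\ep+o(1)$ for small $\ep$, with $c_\ell>0$. Fix $\ep<c_\ell$. Then $F_\la$ tends to zero exponentially and uniformly on $|x|\leq\ep^2$. Since $(\la/2\pi)^{n/2}F_\la\to f$ in the sense of distributions, this contradicts $0\in X$.
\qed

\begin{lem}\label{lem:pair}
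For every $\nu>0$ there are $r>0$, a subspace $L$ and points $x,\xi$ such that
\[
d_X(x+v)<\nu r\;\;(v\in L,\;|v|\leq r),\qquad d_Y(\xi+v)<\nu/r\;\;(v\in L^\perp,\;|v|\leq1/r).
\]
\end{lem}
\pf
For each $a$ choose a nearest point $\pi(a)\in X$. It is a subgradient at $a$ of the finite convex function $\sup_{y\in X}(a\cdot y-|y|^2/2)$. By Alexandrov's theorem, the subdifferential of such a function is differentiable almost everywhere, with symmetric derivative (\cite[Theorem 14.25]{Vi}). So there are a point $a$ and a symmetric matrix $A$ with
\[
\pi(a+v)=\pi(a)+Av+o(|v|).
\]
Let $L$ be the range of $A$, so that $L^\perp=\ker A$, and let $x=\pi(a)$. Then $d_X(x+v)=o(|v|)$ for $v\in L$. This gives the first inequality for all small $r$.

Put $\om(a')=a'-\pi(a')$. Fix $\ep>0$ so small that
\[
|\om(a+\ep v)-\om(a)-\ep v|\leq\nu\ep/2,\quad v\in L^\perp,\;|v|\leq1 .
\]
Apply Lemma \ref{lem:normal} to $\om(a+\ep v)$ with $\la=1/\ep r$. With $\xi_r=\om(a)/\ep r$ we get
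\[
\limsup_{r\to0}\;r\,d_Y(\xi_r+v/r)\leq\nu/2 .
\]
These functions of $v$ are $1$-Lipschitz, so the bound is uniform in $v$. The second inequality follows for small $r$.
\qed

\section{Estimate of $\|v\|$ by $\cE_r(v)$}\label{sec:single}

We pass from almost extremal functions to distributions by recentering in phase space. Devices of this kind go back to Beurling's weak limits and to \cite{Sj3}. Let
\[
Vu(x,\xi)=c\int u(y)e^{-|y-x|^2/2-iy\cdot\xi}dy,
\]
where $c$ makes $V:L^2(\R^n)\to L^2(\R^{2n})$ an isometry. Put
\[
m_u(z)=\int|Vu(z+z')|^2\lr{z'}^{-2n-1}dz',\quad\mbox{so that}\quad\int m_u=C_0\|u\|^2 .
\]

Suppose we are given closed sets $X_k,Y_k$ and functions $v_k$, $k=1,2,\ldots$, such that
\begin{equation}\label{eq:seq}
\|v_k\|=1,\qquad\|\min(1,d_{X_k})v_k\|+\|\min(1,d_{Y_k})\hat v_k\|\leq1/k .
\end{equation}
Let $e_k$ be the restriction of $v_k$ to the complement of $X_k(k^{-1/4})$. Let $\hat e_k'$ be the restriction of $\hat v_k$ to the complement of $Y_k(k^{-1/4})$. Both have norm at most $k^{-3/4}$. For the probability measure $\mu_k=|Vv_k|^2dz$, the set
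\[
Z_k=\{m_{v_k}+k\,m_{e_k}+k\,m_{e'_k}\leq18C_0|Vv_k|^2\}
\]
therefore satisfies $\mu_k(Z_k)\geq5/6$.

\begin{lem}\label{lem:limit}
Let $(x_k,\xi_k)\in Z_k$ along a subsequence. Then there is a tempered distribution $f\neq0$ such that, along a further subsequence and locally uniformly,
\[
d_{X_k}(x_k+x)\leq d_{\supp f}(x)+o(1),\qquad d_{Y_k}(\xi_k+\xi)\leq d_{\supp\hat f}(\xi)+o(1).
\]
\end{lem}
\pf
By translations and modulations we may assume $(x_k,\xi_k)=0$. Since $m_{v_k}>0$, we have $Vv_k(0)\neq0$. Divide $v_k,e_k,e_k'$ by this number. Then $m_{v_k}(0)$ is bounded, while $m_{e_k}(0)$ and $m_{e_k'}(0)$ tend to $0$.

For Schwartz functions $\varphi$ we have $(u,\varphi)=(Vu,V\varphi)$, and $V\varphi$ decreases rapidly. So $e_k,e_k'\to0$ in ${\mathcal S}'$, and a subsequence of $v_k$ converges in ${\mathcal S}'$ to some $f$ with $Vf(0)=1$.

If $d_{X_k}(x)\geq c>0$ for infinitely many $k$, then for those $k$ which are large we have $v_k=e_k$ on $B(x,c/2)$. Hence $x\notin\supp f$. Thus $d_{X_k}\to0$ on $\supp f$. The first assertion follows because the $d_{X_k}$ are $1$-Lipschitz. The second is proved in the same way.
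\qed

\noindent
Proof of Theorem \ref{thm:flat}: We claim that there is $k=k(n,\nu)$ such that $\|v\|\leq k\,\cE_1(v)$ for all $v$, whenever $X,Y$ satisfy \eqref{eq:alt} with $h=1$ for all $L$ and all $r\in[1/k,k]$. If not, we obtain a sequence \eqref{eq:seq}. Pick any points of $Z_k$, and let $f$ be given by Lemma \ref{lem:limit}. Lemma \ref{lem:pair}, applied with $\nu/2$, gives $r$ and $L$ for which $X_k,Y_k$ violate \eqref{eq:alt} for large $k$. This proves the claim.

Now let $X,Y$ be as in the theorem. We may assume that they are nonempty and that $k^2h<1$. By scaling, the claim gives $\|v\|\leq k\,\cE_r(v)$ for the pair $(X,h^{-1}Y)$ and all $r\in[kh,1/k]$. Proposition \ref{pro:energy} then yields $\|1_X1_Y(hD)\|\leq(k^2h)^{s_0/8k^2}$.
\qed

For limit sets, \eqref{eq:alt} may fail. We need a version of the claim that locates the failure.

\begin{pro}\label{pro:single}
For $\nu,\kappa\in(0,1)$ there is an integer $k=k(n,\nu,\kappa)$ with the following property. If $Y$ is $\nu$-porous at scale $1/r$ and
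\begin{equation}\label{eq:half}
\int_{\Fl_\kappa(X,2^jr)}|v|^2\leq\frac12\|v\|^2,\quad j=1,\ldots,k,
\end{equation}
then $\|v\|\leq k\,\cE_r(v)$.
\end{pro}
\pf
By scaling we take $r=1$. If the assertion fails for every $k$, we get a sequence \eqref{eq:seq} such that $Y_k$ is $\nu$-porous at scale $1$ and \eqref{eq:half} holds for $X_k,v_k$.

For $j\leq k$ let $A_{k,j}$ be the set of $(x,\xi)\in Z_k$ such that $B(x,C_1)$ is not contained in $\Fl_\kappa(X_k,2^j)$. For $j>k$ let $A_{k,j}=\emptyset$. The $x$-marginal of $\mu_k$ is the convolution of $|v_k|^2$ with a fixed Gaussian. So, for a suitable $C_1=C_1(n)$,
\[
\mu_k(A_{k,j})\geq1/3-1/6=1/6,\quad j\leq k .
\]
Push $\mu_k$ forward to the compact space $\{0,1\}^{\mathbb N}$ by the indicators of the $A_{k,j}$, and let $\mu$ be a weak limit. Each coordinate equals $1$ with $\mu$-probability at least $1/6$. By Fatou's lemma, the support of $\mu$ contains the indicator of an infinite set $J\subset{\mathbb N}$. Every cylinder around this point has positive measure for all large $k$ in the subsequence. Hence we can choose $(x_k,\xi_k)\in Z_k$ along a subsequence so that, for each $j\in J$,
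\begin{equation}\label{eq:J}
(x_k,\xi_k)\in A_{k,j}\quad\mbox{for all large }k .
\end{equation}

Let $f$ be given by Lemma \ref{lem:limit}. The porosity of $Y_k$ implies $\supp\hat f\neq\R^n$. Applying Lemma \ref{lem:normal} to $\hat f$, we find a unit vector $\om$ with $d_{\supp f}(t\om)=o(|t|)$ as $t\to\pm\infty$. Fix $j\in J$ so large that
\[
C_1\leq\kappa2^j/3\quad\mbox{and}\quad d_{\supp f}(t\om)\leq\kappa2^j/3\;\;\mbox{for}\;\;|t|\leq2^j/\kappa .
\]
By Lemma \ref{lem:limit} we get $B(x_k,C_1)\subset\Fl_\kappa(X_k,2^j)$ for large $k$. This contradicts \eqref{eq:J}.
\qed

\section{Estimate of $T_ru$ near spheres}\label{sec:sphere}

We use the fractal restriction theorem of Du and Zhang \cite[Theorem 2.3]{DuZ} in the following form. Let $n\geq2$ and $0<\alpha\leq n$. Let $E\subset\R^n$ satisfy $|E\cap B(\xi,\la)|\leq A\la^\alpha$ for all $\xi$ and all $\la>0$. Then for every $\ep>0$ and every ball $B$ of radius $N\geq1$,
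\begin{equation}\label{eq:DuZ}
\int_{E\cap B}\Big|\int_{|y'|\leq1}e^{-i(\xi'\cdot y'+\xi_n|y'|^2)}g(y')\,dy'\Big|^2d\xi\leq C_{A,\alpha,\ep}\,N^{\alpha/n+\ep}\|g\|^2 .
\end{equation}

\begin{lem}\label{lem:sphere}
Let $n\geq2$. There are $b\in(0,1/2)$ and $C$, depending only on $n$ and $\nu$, with the following property. Let $S\subset\R^n$ be a round sphere of radius $R$ and of any dimension, and let
\[
r>0,\quad1\leq N\leq(R/r)^{1/2},\quad\rho=(NRr)^{1/2}.
\]
Assume that $Y$ is $\nu$-porous at all scales $\geq1/\rho$ and that $\supp\hat u\subset Y$. Let $T$ be a bounded positive function satisfying \eqref{eq:temp} with $0\leq s\leq1/2$. Then
\[
\int_{S(r)}|Tu|^2\leq CN^{-b}(\rho/r)^{2s}\int(1+d_S/\rho)^{-n-1}|Tu|^2 .
\]
\end{lem}
\pf
Note that $r\leq\rho\leq R$. We first show that for $p\in S$
\begin{equation}\label{eq:local}
\int_{S(r)\cap B(p,2\rho)}|u|^2\leq CN^{-b}\int(1+|x-p|/\rho)^{-2n-3}|u|^2 .
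\end{equation}
We may assume that $N\geq2$, that $p=0$, and that $S$ is the hypersphere of radius $R$ centered at $(0,R)$. On $S(r)\cap B(0,2\rho)$ we have $x_n=|x|^2/2R+O(r)$. Hence $|x_n|\leq CNr$ and $x_n^2/R\leq Cr$, so that $x_n=|x'|^2/2R+O(r)$. In the variables $y'=x'/4\rho$, $y_n=Rx_n/8\rho^2$, this set lies in
\[
\Sigma=\{|y'|\leq1/2,\;\;|y_n-|y'|^2|\leq C/N\}.
\]
Take a Schwartz function $\psi$ with $|\psi|\geq1$ on $B(0,2)$ and $\supp\hat\psi\subset B(0,1)$. The Fourier transform of $\psi(x/\rho)u$ is supported in $Y(1/\rho)$. In the new variables this set becomes
\[
E=\{(4\rho\xi',8\rho^2\xi_n/R):\xi\in Y(1/\rho)\}.
\]

By porosity, if a cube of side at least $C/\rho$ is divided into a fixed large number of equal subcubes, one of them misses $Y(1/\rho)$. Iterating, we find $\alpha=\alpha(n,\nu)\in(n-1,n)$ such that $Y(1/\rho)$ has density at most $C\la^{\alpha-n}$ in every cube of side $\la/\rho$, $\la\geq1$. A cube of side $\la$ in the new variables corresponds to a box with $n-1$ sides $\la/4\rho$ and one side $\la R/8\rho^2\geq\la/8\rho$. This box is covered by cubes of side $\la/\rho$ of comparable total volume. Hence $|E\cap B(\xi,\la)|\leq C\la^\alpha$ for $\la\geq1$. For $\la\leq1$ the same bound is trivial.

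Let $g$ be supported in $\Sigma(1/N)$. Slice this set into translates of the paraboloid, which fill an interval of length $O(1/N)$ in $y_n$. The Cauchy--Schwarz inequality and \eqref{eq:DuZ} give
\[
\int_{E\cap B}|\hat g|^2\leq CN^{-b}\|g\|^2,\qquad b=(n-\alpha)/2n,
\]
for every ball $B$ of radius $N$. If $g$ is supported in $\Sigma$, apply this to the functions with Fourier transforms $\psi((\xi-\xi_B)/N)\hat g(\xi)$. Here $\xi_B$ runs through the centers of a covering of $\R^n$ by such balls with bounded overlap. Summing, we get $\|1_E(D)1_\Sigma\|^2\leq CN^{-b}$. The adjoint estimate, applied to $\psi(x/\rho)u$, is \eqref{eq:local}.

For $x\in B(p,2\rho)$ and any $x'$, \eqref{eq:temp} gives
\[
T(x)^2\leq C(\rho/r)^{2s}(1+|x'-p|/\rho)\,T(x')^2 .
\]
Insert this in \eqref{eq:local} and sum over a maximal $\rho$-separated set of points $p\in S$. The balls $B(p,2\rho)$ cover $S(r)$, and
\[
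\sum_p(1+|x'-p|/\rho)^{-2n-2}\leq C(1+d_S(x')/\rho)^{-n-1}.
\]
This proves the lemma.
\qed

From now on $\nu$ is the constant of Lemma \ref{lem:geom}, and $b$ is the corresponding constant of Lemma \ref{lem:sphere}. If $n=1$, the statements about spheres are void and we take $b=1/4$. Put
\[
\eta=b/256n<1/500,\qquad\tau=h^{1-\eta}.
\]
Let $\fS_h$ be the set of $S\in\fS$ of radius at least $h^{8\eta}$. By Lemma \ref{lem:geom} (ii),
\begin{equation}\label{eq:count}
\#\fS_h\leq Ch^{-8n\eta}=Ch^{-b/32}.
\end{equation}
We cut these spheres off from the weight by taking
\[
X=\{x\in\La(\tau):d_S(x)\geq h^{1-5\eta}\;\mbox{ for all }S\in\fS_h\}.
\]

\begin{pro}\label{pro:cut}
There are $\beta_1,h_0>0$, depending only on $\Ga$, such that $\|1_X1_Y(D)\|\leq h^{\beta_1}$ whenever $h\leq h_0$ and the closed set $Y$ is $\nu$-porous at all scales $\geq h^{-1/2-3\eta/2}$.
\end{pro}
\pf
We may assume that $X,Y\neq\emptyset$. Let $K$ be a large constant, to be fixed below. Take $\kappa$ from Lemma \ref{lem:geom} (iii), $k$ from Proposition \ref{pro:single}, and
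\[
s=\min\{s_0(n,k),\,1/k,\,b\eta/4\}.
\]
Let $\supp\hat u\subset Y$, $r\in[h^{1-2\eta},h^{1-3\eta}]$, and $r'=2^jr$ with $1\leq j\leq k$. For small $h$ we have $\tau\leq\kappa r'$ and $r'\leq h^{1-4\eta}$.

Let $x\in\Fl_\kappa(X,r')$. Then $x\in\Fl_{2\kappa}(\La,r')$, so $x\in S(r')$ for some $S\in\fS$ of radius $R\geq Kr'$. Since $d_X(x)\leq r'$, some point of $X$ is within $2r'<h^{1-5\eta}$ of $S$. Therefore $S\notin\fS_h$, that is $R<h^{8\eta}$.

For such a sphere put $N=(R/r')^\eta\leq h^{-\eta}$. Then $\rho^2=NRr'\leq h^{1+3\eta}$, so Lemma \ref{lem:sphere} applies with $T=T_{r'}$ at scale $r'$. Using $\rho\leq R$ and $2s\leq b\eta/2$, we obtain
\[
\int_{S(r')}|T_{r'}u|^2\leq C(R/r')^{-b\eta/2}\int(1+d_S/R)^{-n-1}|T_{r'}u|^2 .
\]
By Lemma \ref{lem:geom} (ii), among the spheres with radius in a dyadic interval $[R,2R]$, at most $Cm^n$ come within $mR$ of a given point, $m\geq1$. So the sum of $(1+d_S/R)^{-n-1}$ over these spheres is bounded. Summing over dyadic $R\geq Kr'$ gives
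\[
\int_{\Fl_\kappa(X,r')}|T_{r'}u|^2\leq C_2K^{-b\eta/2}\|T_{r'}u\|^2 ,
\]
where $C_2$ is independent of $K$, $k$, $s$ and $h$. We now fix $K$ so that $C_2K^{-b\eta/2}\leq1/8$.

By \eqref{eq:der} we have $T_r\leq T_{r'}\leq2^{ks}T_r\leq2T_r$. Hence $v=T_ru$ satisfies \eqref{eq:half}. Also $Y$ is $\nu$-porous at scale $1/r\geq h^{-1+3\eta}$. Proposition \ref{pro:single} gives $\|T_ru\|\leq k\,\cE_r(T_ru)$ for all $r\in[h^{1-2\eta},h^{1-3\eta}]$. Proposition \ref{pro:energy} now proves the assertion with $\beta_1=\eta s/8k^2$.
\qed

\section{Large spheres}\label{sec:large}

Under stereographic projection the chordal distance becomes $2|x-y|/\lr{x}\lr{y}$. Only the values of $\chi$ near $\La\times\La$ matter in \eqref{eq:FUP}. So, up to unimodular factors, it suffices to study
\[
\cB f(x)=h^{-n/2}\int_{\R^n}e^{i\phi(x,y)/h}\chi(x,y)f(y)\,dy,\quad\phi=\log|x-y|^2,
\]
where $\chi$ is smooth and supported in $\{|x|,|y|\leq c^{-1},\;|x-y|\geq2c\}$ for some $c>0$. The transpose of $\cB$ has the same form. In this section constants may depend on $\chi$, and $h$ is small. Put
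\begin{gather*}
\Theta_x(y)=\nabla_x\phi(x,y)=\frac{2(x-y)}{|x-y|^2},\\
\Omega_x=\{y:c\leq|x-y|\leq3c^{-1}\},\qquad\sigma=h^{1/2-\eta}.
\end{gather*}
The map $\Theta_x$ is a M\"obius map, and
\begin{equation}\label{eq:inv}
|\Theta_x(y)-\Theta_x(y')|=\frac{2|y-y'|}{|x-y|\,|x-y'|}.
\end{equation}
In particular $\Theta_x(E(2\sigma)\cap\Omega_x)\subset(\Theta_xE)(C\sigma)$ for every set $E$. We linearize the phase as in \cite[Section 4]{BD}.

\begin{lem}\label{lem:lin}
For Borel sets $A,A'\subset\R^n$ we have
\[
\|1_A\cB1_{A'}\|\leq C\sup_{x_0\in A}\big\|1_{A\cap B(x_0,\sqrt h)}(x)\,1_{\Theta_{x_0}(A'(\sigma)\cap\Omega_{x_0})}(hD)\big\|+Ch .
\]
\end{lem}
\pf
Choose $\psi$ with $1_{A'}\leq\psi\leq1_{A'(\sigma)}$ and $|\partial^\alpha\psi|\leq C_\alpha\sigma^{-|\alpha|}$. The kernel of $\cB\psi^2\cB^*$ is an integral in $y$ with phase $(\phi(x,y)-\phi(x',y))/h$. By \eqref{eq:inv} and the symmetry of $\phi$, the $y$-gradient of $\phi(x,y)-\phi(x',y)$ has size comparable to $|x-x'|$. Its higher derivatives are $O(|x-x'|)$. Each integration by parts therefore gains a factor $Ch/(\sigma|x-x'|)$.

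Divide $\R^n$ into cubes $Q$ of diameter $\sqrt h$. For nonadjacent cubes the gain is $O(h^\eta)$ at each step, so such pairs contribute $O(h^\infty)$. Hence
\[
\|1_A\cB1_{A'}\|^2\leq\|1_A\cB\psi^2\cB^*1_A\|\leq3^n\sup_Q\|1_{A\cap Q}\cB\psi\|^2+O(h^\infty).
\]
Take $x_0\in A\cap Q$ and write $x=x_0+\sqrt h\,t$. By Taylor's formula,
\[
e^{i\phi(x,y)/h}\chi(x,y)=e^{i\phi(x_0,y)/h}\,e^{i(x-x_0)\cdot\Theta_{x_0}(y)/h}\,a(t,y).
\]
For $|t|\leq2$, the amplitude $a$ has uniformly bounded $t$-derivatives and vanishes unless $y\in\Omega_{x_0}$. Cut off in $t$ and expand in a Fourier series. For $|t|\leq1$ this gives $a=\sum_je^{ij\cdot t}a_j(y)$ with $\sum_j\sup|a_j|\leq C$. The substitution $\xi=\Theta_{x_0}(y)$ has Jacobian bounded above and below on $\Omega_{x_0}$, and the lemma follows.
\qed

Apply Lemma \ref{lem:lin} with $A=X$ and $A'=\La(\tau)$. By Lemma \ref{lem:geom} (i), the set $Y=h^{-1}\big((\Theta_{x_0}\La)(C\sigma)\big)$ is $\nu$-porous at all scales $\geq C\sigma/\nu h$. For small $h$ this threshold is less than $h^{-1/2-3\eta/2}$. So Proposition \ref{pro:cut} gives
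\begin{equation}\label{eq:one}
\|1_X\cB1_{\La(\tau)}\|\leq Ch^{\beta_1}.
\end{equation}
It remains to treat the neighborhoods of the spheres that were cut off.

\begin{pro}\label{pro:large}
Uniformly in $S\in\fS_h$, with $A=S(h^{1-5\eta})$, we have
\[
\|1_A\cB1_{\La(\tau)}\|\leq Ch^{b/16}.
\]
\end{pro}
\pf
We first consider $A'=\La(\tau)\setminus S(h^{1/4})$ and apply Lemma \ref{lem:lin} to the transpose of $\cB$. For $y_0\in A'$ let $S^*=\Theta_{y_0}S$. After a Fourier transform and a dilation, the norm to be estimated is at most
\[
\|1_{S^*(r)}(x)\,1_Y(D)\|,\qquad r=C\sigma,\quad Y=-h^{-1}\La(\tau).
\]
Since $d_S(y_0)\geq h^{1/4}$, the radius $R^*$ of the sphere $S^*$ is at most $2h^{-1/4}$. By \eqref{eq:inv} it is at least $h^{8\eta}/C$. Take $N=h^{-1/8}$. Then
\[
N\leq(R^*/r)^{1/2},\qquad\rho^2=NR^*r\leq Ch^{1/8-\eta}.
\]
The set $Y$ is $\nu$-porous at all scales $\geq h^{-\eta}/\nu$, hence at all scales $\geq1/\rho$. Lemma \ref{lem:sphere} with $T=1$ and $s=0$ gives $\|1_A\cB1_{A'}\|\leq Ch^{b/16}$.

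We next consider $A'=S(h^{1/4})$. Enlarge $S$ to a hypersphere with the same center $p$ and the same radius $R$, where $h^{8\eta}\leq R\leq C$. Let $x_0\in A$ and $e=x_0-p$, so that $|e|\geq R/2$. For every $z$ we have
\[
|z-p|^2-|x_0-p|^2=|z-x_0|^2+2(z-x_0)\cdot e .
\]
For $z=x\in A\cap B(x_0,\sqrt h)$ this shows $(x-x_0)\cdot e=O(h^{1-5\eta})$. For $z=y\in A'(\sigma)\cap\Omega_{x_0}$, division by $|y-x_0|^2$ shows $\Theta_{x_0}(y)\cdot e=1+O(h^{1/4})$.

Thus the two sets in Lemma \ref{lem:lin} lie in slabs orthogonal to the same vector $e$, of widths $Ch^{1-13\eta}$ and $Ch^{1/4-8\eta}$. The Hilbert--Schmidt bound in the variable along $e$ gives
\[
\|1_A\cB1_{A'}\|^2\leq Ch^{-1}h^{1-13\eta}h^{1/4-8\eta}\leq Ch^{1/8}.
\]
Adding the two estimates proves the proposition.
\qed

\noindent
Proof of Theorem \ref{thm:main}: The parameters have been fixed in the following order. The group $\Ga$ determines $\nu$, $b$ and $\eta$. These determine $K$, then $\kappa$, $k$ and $s$, and finally $\beta_1$. None of them depends on $\chi$. The set $\La(\tau)$ is covered by $X$ and the sets $S(h^{1-5\eta})$, $S\in\fS_h$. So \eqref{eq:count}, \eqref{eq:one} and Proposition \ref{pro:large} give
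\[
\|1_{\La(\tau)}\cB1_{\La(\tau)}\|\leq Ch^{\beta_1}+Ch^{b/32}.
\]
For $\theta=1-\eta/2$ and any $C_1$, the spherical neighborhood $\La(C_1h^\theta)$ is contained in $\La(\tau)$ when $h$ is small. Hence \eqref{eq:FUP} holds with $\beta_0=\min(\beta_1,b/32)$, and Lemma \ref{lem:DZ} gives the gap and the resolvent bound.
\qed

\begin{thebibliography}{99}
\bibitem{BLT} A.~Backus, J.~Leng and Z.~Tao, The fractal uncertainty principle via Dolgopyat's method in higher dimensions, Anal. PDE 18 (2025).
\bibitem{BD} J.~Bourgain and S.~Dyatlov, Spectral gaps without the pressure condition, Ann. of Math. 187 (2018), 825--867.
\bibitem{CG} S.~S.~Chen and L.~Greenberg, Hyperbolic spaces, in Contributions to Analysis, Academic Press, 1974, 49--87.
\bibitem{Co} A.~Cohen, Fractal uncertainty in higher dimensions, Ann. of Math. 202 (2025).
\bibitem{Co2} A.~Cohen, Fractal uncertainty for discrete 2D Cantor sets, Anal. PDE 18 (2025).
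\bibitem{DuZ} X.~Du and R.~Zhang, Sharp $L^2$ estimates of the Schr\"odinger maximal function in higher dimensions, Ann. of Math. 189 (2019), 837--861.
\bibitem{Dy} S.~Dyatlov, An introduction to fractal uncertainty principle, J. Math. Phys. 60 (2019), 081505.
\bibitem{DZ} S.~Dyatlov and J.~Zahl, Spectral gaps, additive energy, and a fractal uncertainty principle, Geom. Funct. Anal. 26 (2016), 1011--1094.
\bibitem{HS} R.~Han and W.~Schlag, A higher-dimensional Bourgain--Dyatlov fractal uncertainty principle, Anal. PDE 13 (2020), 813--863.
\bibitem{Ho} L.~H\"ormander, The Analysis of Linear Partial Differential Operators I, Springer, 1990.
\bibitem{LO} M.~Lee and H.~Oh, Orbit closures of unipotent flows for hyperbolic manifolds with Fuchsian ends, Geom. Topol. 28 (2024).
\bibitem{MM} R.~Mazzeo and R.~Melrose, Meromorphic extension of the resolvent on complete spaces with asymptotically constant negative curvature, J. Funct. Anal. 75 (1987), 260--310.
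\bibitem{MMO} C.~McMullen, A.~Mohammadi and H.~Oh, Geodesic planes in hyperbolic 3-manifolds, Invent. Math. 209 (2017), 425--461.
\bibitem{Mo} C.~C.~Moore, Ergodicity of flows on homogeneous spaces, Amer. J. Math. 88 (1966), 154--178.
\bibitem{MS} S.~Mozes and N.~Shah, On the space of ergodic invariant measures of unipotent flows, Ergodic Theory Dynam. Systems 15 (1995), 149--159.
\bibitem{Na} F.~Naud, Expanding maps on Cantor sets and analytic continuation of zeta functions, Ann. Sci. \'Ecole Norm. Sup. 38 (2005), 116--153.
\bibitem{Ni} T.~Nishitani, On the Cauchy problem for differential operators with double characteristics, a transition from effective to non-effective characteristics, arXiv preprint, January 2016.
\bibitem{Pa} S.~J.~Patterson, The limit set of a Fuchsian group, Acta Math. 136 (1976), 241--273.
\bibitem{Ra} M.~Ratner, On Raghunathan's measure conjecture, Ann. of Math. 134 (1991), 545--607.
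\bibitem{Sj1} J.~Sj\"ostrand, Singularit\'es analytiques microlocales, Ast\'erisque 95 (1982).
\bibitem{Sj2} J.~Sj\"ostrand, Geometric bounds on the density of resonances for semiclassical problems, Duke Math. J. 60 (1990), 1--57.
\bibitem{Sj3} J.~Sj\"ostrand, Wiener type algebras of pseudodifferential operators, S\'eminaire \'Equations aux D\'eriv\'ees Partielles, \'Ecole Polytechnique, 1994--1995.
\bibitem{St} L.~Stoyanov, Spectra of Ruelle transfer operators for Axiom A flows, Nonlinearity 24 (2011), 1089--1120.
\bibitem{Su} D.~Sullivan, The density at infinity of a discrete group of hyperbolic motions, Publ. Math. IH\'ES 50 (1979), 171--202.
\bibitem{Vi} C.~Villani, Optimal Transport, Old and New, Springer, 2009.
\bibitem{Zw} M.~Zworski, Mathematical study of scattering resonances, Bull. Math. Sci. 7 (2017), 1--85.
\end{thebibliography}

\end{document}
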